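\documentclass[12pt, oneside]{amsart}
\usepackage{amssymb, mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cR}{\mathscr{R}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\vol}{vol}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

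\begin{document}

\title[Selmer groups in the large degree limit]{The distribution of $2^\infty$-Selmer groups of all elliptic curves in a large degree limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conjecture of Bhargava, Kane, Lenstra, Poonen, and Rains on $2^\infty$-Selmer groups holds, up to an arbitrarily small error, for the family of all elliptic curves over $F(\sqrt D)$ ordered by the usual height. Here $F$ is any totally real field of large degree, and $D$ is any positive squarefree integer outside a set of density zero. In particular, in this limit the $2$-Selmer ranks follow the Poonen--Rains law, and the $2$-primary Tate--Shafarevich groups, modulo their divisible parts, follow Delaunay's law.
\end{abstract}

\maketitle

\section{Introduction}

Let $E : y^2 = x^3 + Ax + B$ be an elliptic curve over a number field $K$. Its $2^\infty$-Selmer group lies in an exact sequence
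\[0 \to E(K) \otimes \Q_2/\Z_2 \to \Sel_{2^\infty}(E) \to \Sha(E)[2^\infty] \to 0,\]
and it is determined up to isomorphism by the integers
\[r_e(E) = \dim_{\F_2} 2^{e-1}\big(\Sel_{2^\infty}(E)[2^e]\big), \qquad e \ge 1.\]
We order curves by the height of $(A, B)$ in the weighted projective line $\mathbb{P}(4,6)$. For totally real $K$, this is
\[H(E) = N(\mathfrak a)^{-1} \prod_{v \mid \infty} \max\big(|A|_v^{1/4}, |B|_v^{1/6}\big),\]
where $\mathfrak a$ is the smallest fractional ideal with $A \in \mathfrak a^4$ and $B \in \mathfrak a^6$.

Write $P(j \mid r)$ for the probability that a uniformly random alternating $r \times r$ matrix over $\F_2$ has kernel of dimension $j$, and put
\[\alpha_r = \prod_{j \ge 0} (1 + 2^{-j})^{-1} \cdot \prod_{j = 1}^r \frac{2}{2^j - 1}.\]
Let $\mu$ be the probability distribution on groups for which $r_1, r_2, \dots$ is the Markov chain with initial law $\alpha$ and transitions $P$. This is the limiting law of the kernel of a large random alternating $2$-adic matrix acting on $(\Q_2/\Z_2)^N$, with $N$ of random parity. For $r \in \{0,1\}$ and a finite symplectic $2$-group $G$, it is given by
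\[\mu\big((\Q_2/\Z_2)^r \oplus G\big) = \frac12 \cdot \frac{|G|^{1-r}}{|\mathrm{Sp}(G)|} \prod_{i > r} (1 - 2^{1 - 2i}).\]
The following is the case $p = 2$ of the conjecture of Bhargava, Kane, Lenstra, Poonen, and Rains \cite{BKLPR}. It combines the predictions of Poonen and Rains \cite{PR} for $\Sel_2$ with those of Delaunay \cite{Del} for $\Sha$.

\begin{conj}\label{conj:main}
When all elliptic curves over $K$ are ordered by height, $\Sel_{2^\infty}(E)$ has distribution $\mu$.
\end{conj}

Much is known for the quadratic twists of a single curve. Heath-Brown \cite{HB} found the law $\alpha$ for the congruent number curves. Swinnerton-Dyer \cite{SD} and Kane \cite{Kane} extended this to other curves with full two torsion, and Smith recast their work as a theorem on alternating matrices of Legendre symbols in \cite{Smi16}. Smith later obtained all of $\mu$ in many twist families \cite{Smi17, Smi22}.

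For the family of all curves, the published evidence over number fields comes from low moments. Over $\Q$, the average size of $\Sel_2$ is $3$ \cite{BS} and its second moment is at most $15$ \cite{BSS}. We will use the extension of the first result to number fields.

\begin{thm}[Bhargava--Shankar--Wang {\cite[Theorem 4]{BSW}}]\label{thm:BSW}
When all elliptic curves over a number field are ordered by height, the average size of $\Sel_2(E)$ is $3$.
\end{thm}

These moments do not determine the probability of even one value of $r_1$. Over $\F_q(t)$, Feng, Landesman, and Rains \cite{FLR} obtain the predicted distribution by letting $q$ grow along with the height. We prove a theorem of this kind in characteristic zero, with the degree of the field in the role of $q$.

\begin{thm}\label{thm:main}
Given $\epsilon > 0$, there is an $n_0$ with the following property. Let $F$ be any totally real field of degree at least $n_0$. Then, for a density one set of positive squarefree integers $D$, the field $K = F(\sqrt D)$ satisfies
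\[\limsup_{X \to \infty} \sum_G \left| \frac{\#\{E/K : H(E) \le X,\ \Sel_{2^\infty}(E) \cong G\}}{\#\{E/K : H(E) \le X\}} - \mu(G) \right| \le \epsilon.\]
The sum is over isomorphism classes of groups.
\end{thm}

\begin{cor}\label{cor:main}
If $n_0$ is large enough, the following hold for these fields.
\begin{enumerate}
\item For every $r$, the upper and lower densities of the curves with $\dim \Sel_2(E) = r$ are within $\epsilon$ of $\alpha_r$.
\item At least $20.9\%$ of curves have rank zero and $\Sha(E)[2] = 0$, and at least $29\%$ have rank zero and $\Sha(E)[2^\infty]$ finite and nontrivial.
\item Among pairs $(E, \kappa)$ with $0 \ne \kappa \in \Sel_2(E)$, the genus one curve attached to $\kappa$ violates the Hasse principle in a proportion at least $3/4 - \epsilon$ of cases.
\end{enumerate}
\end{cor}

Our fields have many quadratic characters that are ramified only at two real places. Twisting by such a character preserves the height, and it often changes the $2$-Selmer conditions at exactly one place. As in the work of Mazur and Rubin \cite{MR}, the effect of this change is governed by global duality. The $2$-Selmer groups of the resulting twists of a curve are the kernels of the principal submatrices of one alternating matrix over $\F_2$. Theorem \ref{thm:BSW} and a count of orbits for an anisotropic form of $\mathrm{SO}_3$ show that this matrix is quasirandom. In this way two first moments determine the whole law of $r_1$.

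For the higher $r_e$, Smith's method is not available, since our characters are fixed and there is no prime to vary. In fact we prove no equidistribution statement beyond the first $2$-adic digit. We use only that the higher digits of the matrix depend polynomially on the twist. This is the familiar congruence among the values of an element of a group ring, which also underlies recent $2$-converse theorems; see \cite[Section 2]{BT}. Theorem \ref{thm:matrix} shows that quasirandomness modulo $2$ then forces every higher Cassels--Tate pairing to be uniform, whatever the polynomials are.

Theorem \ref{thm:main} does not prove Conjecture \ref{conj:main} over $\Q$ or over any other single field, since the argument needs many real places. It also says nothing about odd primes, and we give no explicit value for $n_0$.

\section{From Selmer groups to matrices}

From now on, $F$ is a totally real field of degree $n \ge 2$, with real places numbered by $[n] = \{1, \dots, n\}$. We call a finite place \emph{small} if it divides a prime $p \le n^2$.

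\begin{defn*}
A totally real quadratic extension $K/F$ is \emph{admissible} if there are $d_1, \dots, d_n \in F^\times$ such that
\begin{itemize}
\item $d_a$ is negative at the place $a$ and positive at the other real places of $F$,
\item $d_a$ is a square at every small place, and
\item $d_a \mathcal O_K$ is the square of an ideal.
\end{itemize}
\end{defn*}

\begin{lem}\label{lem:fields}
The field $F(\sqrt D)$ is admissible for a density one set of positive squarefree $D$.
\end{lem}
\begin{proof}
Consider the prime ideals of $F$ with a generator that has the signs required of $d_a$ and is $1$ modulo $8\prod_{p \le n^2} p$. They are the primes in a ray class. So the rational primes that lie below them and are unramified in $F$ have divergent reciprocal sum. Almost every squarefree $D$ is therefore divisible by one such prime for each $a$. The corresponding prime of $F$ ramifies in $F(\sqrt D)$, and we take $d_a$ to be its generator.
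\end{proof}

Fix an admissible $K$. For $S \subseteq [n]$, let $E^S$ be the twist of $E$ by $d_S = \prod_{a \in S} d_a$. The extension $K(\sqrt{d_S})/K$ is unramified at every finite place. If $d_S\mathcal O_K = \mathfrak d^2$, then replacing $(A, B)$ by $(d_S^2A, d_S^3B)$ multiplies $\mathfrak a$ by $\mathfrak d$ and the archimedean part of the height by $N\mathfrak d$. Hence
\[H(E^S) = H(E).\]

Write $f(x) = x^3 + Ax + B$. Let $\Omega = \Omega(E)$ be the set of real places of $K$ at which $f$ has three real roots. Let $I = I(E)$ be the set of $a \in [n]$ such that exactly one of the two places above $a$ lies in $\Omega$, and call this place $v_a$.

\begin{defn*}
Choose $C_K$ so that condition (G3) below fails for a set of curves of upper density at most $1/n$. We call $E$ \emph{good} if
\begin{itemize}
\item[(G1)] $f$ is irreducible over $K$,
\item[(G2)] the minimal discriminant has valuation at most $1$ at each finite place that is not small,
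\item[(G3)] it has valuation at most $C_K$ at each small place, and
\item[(G4)] $|I(E)| \ge n/10$.
\end{itemize}
\end{defn*}
The sets $\Omega$ and $I$ and all four conditions are unchanged when $E$ is replaced by $E^S$.

Next we define the matrices that will appear. For a matrix $M$, we write $M[S, T]$ for the submatrix with rows $S$ and columns $T$, and we put $M[S] = M[S,S]$.

\begin{defn*}
For a square matrix $M$ over $\Z_2$ and $e \ge 1$, put
\[W_e(M) = \{w \bmod 2 \,:\, Mw \equiv 0 \bmod 2^e\}.\]
We say that $M$ has \emph{Cassels type} if, for every $e \ge 1$, the rule
\[b_e(w, w') = 2^{-e}\, {w'}^{\top} M w \bmod 2 \qquad (Mw \equiv Mw' \equiv 0 \bmod 2^e)\]
defines an alternating form on $W_e(M)$ with kernel $W_{e+1}(M)$.
\end{defn*}

\begin{defn*}
A \emph{system} on a finite set $I$ is a collection of numbers $c(a, b, T) \in \Z_2$, for $a, b \in I$ and $T \subseteq I$, with two properties. First, the matrix $\mathbf B = (c(a,b,\emptyset) \bmod 2)$ is alternating. We call it the \emph{reduction} of the system. Second, for every $S \subseteq I$, the matrix
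\[M_S = \Big( \sum_{T \subseteq S} 2^{|T|}\, c(a, b, T) \Big)_{a, b \in S}\]
has Cassels type.
\end{defn*}

\begin{thm}\label{thm:system}
Let $E$ be good, with $\Sel_2(E) = 0$. There is a system on $I(E)$ such that, for all $S \subseteq I(E)$, the group $\Sel_{2^\infty}(E^S)$ is isomorphic to the kernel of $M_S$ on $(\Q_2/\Z_2)^S$. In particular, $r_e(E^S) = \dim W_e(M_S)$. The reduction of this system is the matrix $\mathbf B(E)$ defined in \eqref{eq:B} below.
\end{thm}

We prove this first modulo $2$ and then in general.

\subsection{The matrix modulo two}\label{ssec:mod2}

Let $E$ be good. At a finite place, the Kummer image in $H^1(K_v, E[2])$ is the same for all $E^S$. At a small place, this is because the twists are locally isomorphic. At any other finite place, the component groups are trivial by (G2), so each Kummer image is the unramified subgroup. Let $\cS = \cS(E)$ be the group of classes in $H^1(K, E[2])$ that lie in the Kummer image at every finite place.

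Over any field $k \supseteq K$, the group $H^1(k, E[2])$ consists of the square classes $\delta$ of square norm in $k[\theta] = k[x]/(f)$. Following Bhargava and Gross \cite[Sections 4--5]{BG}, we attach to $\delta$ the ternary quadratic form
\[Q_\delta(u) = \mathrm{Tr}\big(\delta u^2/f'(\theta)\big), \qquad u \in k[\theta].\]
Its determinant is $-1$ modulo squares. Over a local field, each class in the Kummer image is represented by some $\delta = x_0 - \theta$, and then $Q_\delta(1) = 0$. So $Q_\delta$ is isotropic for these classes.

At a real place outside $\Omega$, we have $H^1(K_v, E[2]) = 0$. For $v \in \Omega$, we record a class by its signs at the three roots of $f$ in increasing order. Then $H_v = H^1(K_v, E[2])$ has three nonzero elements
\[u^+ = (+,-,-), \qquad u^- = (-,-,+), \qquad u^0 = (-,+,-).\]
The Kummer image of $E$ is generated by $u^+$, and that of a negative twist is generated by $u^-$. Since $f'$ has signs $(+,-,+)$, the form $Q_\delta$ is definite exactly when $\delta = u^0$. We will use two global facts.
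\begin{itemize}
\item[(R)] By Hilbert reciprocity, a class in $\cS$ equals $u^0$ at an even number of places.
\item[(D)] Let $\Sigma \subseteq \Omega$. By Poitou--Tate duality, the classes of $\cS$ that lie in $\langle u^+ \rangle$ at all places of $\Omega - \Sigma$ have image of dimension $|\Sigma|$ in $\bigoplus_{v \in \Sigma} H_v$. This image is its own orthogonal complement; see \cite[Section 3]{MR}.
\end{itemize}

For $\kappa \in \cS$, write $\kappa_v = \lambda_v(\kappa) u^- + \lambda'_v(\kappa) u^+$. If $S \subseteq I$, then $\Sel_2(E^S)$ is cut out of $\cS$ by $\lambda'_{v_a} = 0$ for $a \in S$ and by $\lambda_v = 0$ for all other $v \in \Omega$.

\begin{lem}\label{lem:kill}
Let $Z \subseteq I$ have size $\dim \Sel_2(E)$. Then $\Sel_2(E^Z) = 0$ if and only if the localization map $\Sel_2(E) \to \bigoplus_{a \in Z} \langle u^+ \rangle$ at the places $v_a$ is an isomorphism.
\end{lem}
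\begin{proof}
The kernel of this map lies in $\Sel_2(E^Z)$. If the map is an isomorphism, then the image in (D) for these places is exactly $\bigoplus \langle u^+ \rangle$. A class of $\Sel_2(E^Z)$ then vanishes at all of them, so it lies in the kernel and is zero.
\end{proof}

Now suppose that $\Sel_2(E) = 0$. Then $(\lambda_v)_v : \cS \to \F_2^{\Omega}$ is injective, and it is bijective by (D). So we can write $\lambda'_v = \sum_w \gamma_{vw} \lambda_w$. By (R), the quadratic form $\sum_v \lambda_v \lambda'_v$ vanishes identically, so $(\gamma_{vw})$ is alternating. We put
\begin{equation}\label{eq:B}
\mathbf B(E) = (\gamma_{v_a v_b})_{a, b \in I}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:system}}

Let $L = K(\sqrt{d_a} : a \in I)$, and let $\sigma_a \in \Gal(L/K)$ change the sign of $\sqrt{d_a}$ alone. The group ring $R = \Z_2[\Gal(L/K)]$ is local, with maximal ideal $\mathfrak m$. Let $\chi_S : R \to \Z_2$ be the character attached to $d_S$.

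Let $\cA$ be the group of classes in $H^1(L, E[2^\infty])$ that vanish in $H^1(L_w, E)$ at every finite place $w$. Define $\cA_S \subseteq H^1(K, E^S[2^\infty])$ in the same way. By (G1), we have $E(L)[2] = 0$. At a finite place, either $L_w = K_v$, or $L_w/K_v$ is unramified and $E^S$ has trivial component group. In both cases $H^1(K_v, E^S) \to H^1(L_w, E)$ is injective \cite[I.3.8]{Mil}. So restriction identifies $\cA_S$ with the $\chi_S$-eigenspace of $\cA$, and it gives
\[\cS = \cA_S[2] = \cA[\mathfrak m].\]

We now lift $\lambda_v$ and $\lambda'_{v_a}$ to the Pontryagin dual $\cA^\vee$. For $v \in \Omega$, let $c_v \in \Gal(L/K)$ be complex conjugation at $v$, with fixed field $L^+$. The classes of $\cA$ fixed by $c_v$ descend to $H^1(L^+, E[2^\infty])$. Localizing at a real place of $L^+$ above $v$ maps them to
\[H^1(\R, E[2^\infty]) = H^1(\R, E) \cong \tfrac12\Z/\Z.\]
Let $\xi_v : \cA \to \Q_2/\Z_2$ be any extension of this map. For $v = v_a$, we have $c_v = \sigma_a$, and the classes negated by $c_v$ descend to $H^1(L^+, E^{\{a\}}[2^\infty])$. Localizing these and extending gives $\xi'_a \in \cA^\vee$.

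On $\cS$, these maps restrict to $\lambda_v$ and $\lambda'_{v_a}$. On $\cA_S$, localization at $v$ is given by $\xi'_a$ if $v = v_a$ with $a \in S$, and by $\xi_v$ for every other $v \in \Omega$. The common kernel of these localizations is $\Sel_{2^\infty}(E^S)$.

The $\lambda_v$ form a basis of $\cS^\vee = \cA^\vee/\mathfrak m \cA^\vee$. By Nakayama's lemma for compact modules, the $\xi_v$ generate $\cA^\vee$ over $R$. Write $\xi'_a = \sum_v \Gamma_{av}\xi_v$ with $\Gamma_{av} \in R$, and define $c(a, b, T)$ by
\[\Gamma_{a v_b} = \sum_{T \subseteq I} c(a, b, T) \prod_{i \in T} (1 - \sigma_i).\]
Then $M_S = (\chi_S(\Gamma_{av_b}))_{a, b \in S}$, and the reduction is $\mathbf B(E)$. The coordinates $\xi_v$ embed $\cA_S$ in $(\Q_2/\Z_2)^\Omega$, with image containing all the $2$-torsion. Regard $\ker M_S$ as a subgroup of $(\Q_2/\Z_2)^\Omega$ supported on the $v_a$ with $a \in S$. We have shown that
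\[\Sel_{2^\infty}(E^S) = \cA_S \cap \ker M_S.\]

We claim that each $\kappa \in \Sel_{2^\infty}(E^S)$ lies in $2\cA_S$. The obstruction to halving $\kappa$ is a locally trivial class in $H^2(K, E[2])$. The group of such classes is dual to a subgroup of $\Sel_2(E) = 0$, so $\kappa = 2z$ for some $z \in H^1(K, E^S[2^\infty])$. The cokernel of
\[H^1(K, E[2]) \to \bigoplus_{v \nmid \infty} H^1(K_v, E^S)[2]\]
is dual to the group of classes in $\cS$ that vanish at all real places. This group is also contained in $\Sel_2(E)$. So we can modify $z$ to lie in $\cA_S$, which proves the claim.

It follows that every half of $\kappa$ in $(\Q_2/\Z_2)^\Omega$ lies in $\cA_S$. By induction on the order of an element, we get $\ker M_S = \Sel_{2^\infty}(E^S)$.

It remains to check that $M_S$ has Cassels type. Take Selmer classes $\kappa = w/2^e$ and $\kappa' = w'/2$ with $w, w' \in \Z_2^S$, and put $z = w/2^{e+1} \in \cA_S$. Since $2z = \kappa$, the Cassels--Tate pairing $\langle \kappa, \kappa' \rangle$ is the sum over $v$ of the local Tate pairings of $z_v \in H^1(K_v, E^S)[2]$ with $\kappa'_v \in E^S(K_v)/2E^S(K_v)$; see \cite[I.6]{Mil}. Only the places $v_a$ with $a \in S$ contribute. At such a place both groups have order two, $z_v$ equals $(M_Sz)_a$, and $\kappa'_v$ is nonzero exactly when $w'_a$ is odd. Thus
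\[\langle \kappa, \kappa' \rangle = {w'}^{\top} M_S w / 2^{e+1}.\]
By Cassels' theorem \cite{Cas}, the pairing is alternating, and its kernel is the maximal divisible subgroup. Hence $(2^{e-1}\kappa, \kappa') \mapsto \langle \kappa, \kappa'\rangle$ is a well-defined alternating form on $W_e(M_S)$ with kernel $W_{e+1}(M_S)$. This form is $b_e$. \qed

\section{Distribution results}

We measure the quasirandomness of an alternating matrix $\mathbf B$ on $I$ by
\[\dev \mathbf B = \frac{1}{|I|^2} \sum_{a, b \in I} \Big( \frac{1}{|I|} \sum_{c \in I} (-1)^{\mathbf B_{ac} + \mathbf B_{bc}} \Big)^2.\]
By the theorem of Chung, Graham, and Wilson \cite{CGW}, if $\dev \mathbf B \to 0$, then a random principal submatrix of $\mathbf B$ of any fixed size tends in distribution to a uniformly random alternating matrix. For even $k$, let $p_k$ be the probability that a uniformly random alternating $k \times k$ matrix over $\F_2$ is invertible. We have $p_k > 0.4$.

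For $\kappa \in \cS(E)$ and $a \in I(E)$, let $\varepsilon_a(\kappa)$ be $1$ if $\kappa_{v_a} = 0$ and $-1$ otherwise. Let $\beta(\kappa)$ be the average of $\varepsilon_a(\kappa)$ over $a \in I(E)$. Theorem \ref{thm:main} rests on the next two results.

\begin{prop}\label{prop:quasi}
Let $K$ run through admissible fields with $n \to \infty$, and let $X$ be sufficiently large in terms of $K$. Let $\EE$ denote the average over good curves of height at most $X$. Then
\begin{enumerate}
\item a proportion $1 - o(1)$ of the curves of height at most $X$ are good,
\item $\EE \sum_{0 \ne \kappa \in \Sel_2(E)} \beta(\kappa)^2 = o(1)$, and
\item $\EE\big[ \mathbf 1_{\Sel_2(E) = 0} \cdot \dev \mathbf B(E) \big] = o(1)$.
\end{enumerate}
\end{prop}

\begin{thm}\label{thm:matrix}
Fix nonnegative integers $r = r_1, r_2, \dots, r_e$ and $\epsilon > 0$. For every sufficiently large even $k$, the following holds. Take a sequence of systems on sets $I$ with $|I| \to \infty$, whose reductions satisfy $\dev \mathbf B \to 0$. Choose disjoint $Z, Y \subseteq I$ of sizes $r$ and $k$ uniformly at random. Then the probability that
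\[\mathbf B[Y] \text{ is invertible} \quad\text{and}\quad \dim W_i(M_{Z \cup Y}) = r_i \text{ for all } i \le e\]
is eventually within $\epsilon$ of
\begin{equation}\label{eq:target}
p_k \cdot 2^{-r(r-1)/2} \prod_{i < e} P(r_{i+1} \mid r_i).
\end{equation}
\end{thm}

Before proving these, we deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:fields}, it is enough to prove convergence to $\mu$ along any sequence $(K, X)$ as in Proposition \ref{prop:quasi}. Let $E$ be a uniformly random good curve of height at most $X$. By Theorem \ref{thm:BSW}, we may assume that
\begin{equation}\label{eq:three}
\EE\, |\Sel_2(E)| \le 3 + o(1).
\end{equation}
Fix $r = r_1, \dots, r_e$. Let $\pi$ be the probability that $r_i(E) = r_i$ for all $i \le e$, and let $\pi_0$ be the probability that $\Sel_2(E) = 0$. Choose $k$ and random $Z, Y \subseteq I(E)$ as in Theorem \ref{thm:matrix}. Twisting preserves goodness, height, and $I(E)$. So the triples $(E^Z, Z, Y)$ and $(E^{Z \cup Y}, Z, Y)$ have the same distribution as $(E, Z, Y)$. We compute in two ways the probability that
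\[r_i(E) = r_i \text{ for } i \le e, \qquad \Sel_2(E^Z) = 0, \qquad \Sel_2(E^{Z \cup Y}) = 0.\]

Start from $E$, and suppose that $\dim \Sel_2(E) = r$. By Proposition \ref{prop:quasi}(2), we may assume that $\beta(\kappa) = o(1)$ for all nonzero $\kappa \in \Sel_2(E)$. By Fourier inversion, localization at a random $v_a$ is then a nearly uniform linear functional on $\Sel_2(E)$. Lemma \ref{lem:kill} shows that $\Sel_2(E^Z) = 0$ with probability $g_r + o(1)$, where $g_r = \prod_{j=1}^r (1 - 2^{-j})$. Given this, the last condition says that $\mathbf B(E^Z)[Y]$ is invertible. By Proposition \ref{prop:quasi}(3), the whole event has probability
\[\pi\, g_r\, p_k + o(1).\]

Now start from $E_0 = E^{Z \cup Y}$. By Theorem \ref{thm:system}, the event says that $\Sel_2(E_0) = 0$ and that the system of $E_0$ satisfies the condition in Theorem \ref{thm:matrix}. So its probability is within $\epsilon + o(1)$ of $\pi_0$ times \eqref{eq:target}. As $\epsilon$ is arbitrary and $2^{-r(r-1)/2}/g_r = \alpha_r/\alpha_0$, we find that
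\[\pi = \frac{\pi_0}{\alpha_0} \cdot \alpha_r \prod_{i < e} P(r_{i+1} \mid r_i) + o(1).\]
By \eqref{eq:three}, the distribution of $r_1$ is tight. Taking $e = 1$ and summing over $r$ therefore gives $\pi_0 \to \alpha_0$.

Once $r_e(E) \le 1$, Cassels' theorem shows that all later $r_i(E)$ equal $r_e(E)$. So the probability of each group in the support of $\mu$ tends to its $\mu$-measure. Since $\mu$ is a probability measure on a countable set, this gives convergence in total variation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first two parts are immediate, as $\alpha_0 = 0.2097\ldots$ and $\mu$ gives mass $1/2$ to finite groups. For the third, note that $\sum_r 2^r\alpha_r = 3$. Comparing this with Theorem \ref{thm:BSW}, we see that along a sequence $(K, X)$ as above, any set of curves of proportion $o(1)$ contributes $o(1)$ to the average of $|\Sel_2(E)|$. We may thus assume that $E(K)[2] = 0$ and that the Selmer corank is at most one. The number of nonzero Selmer classes coming from $E(K)$ is then at most the corank, which has average $1/2 + o(1)$. The number of all nonzero Selmer classes has average $2 + o(1)$.
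\end{proof}

The next two subsections prove Theorem \ref{thm:matrix}, and the last one proves Proposition \ref{prop:quasi}.

\subsection{Theorem \ref{thm:matrix} for independent bits}

In this subsection, $Z$ and $Y$ are fixed disjoint sets of sizes $r$ and $k$, and $y$ runs over the alternating matrices over $\F_2$ indexed by $Z \cup Y$.

\begin{prop}\label{prop:bits}
Suppose that, for each $y$, we have a matrix $M(y) \equiv y \bmod 2$ of Cassels type, with entries
\[M(y)_{ab} = \sum_{T \subseteq Z \cup Y} 2^{|T|} c_{abT}(y),\]
where $c_{abT}(y) \in \Z_2$ depends only on $y[T \cup \{a, b\}]$. For uniformly random $y$, the probability that $y[Y]$ is invertible and $\dim W_i(M(y)) = r_i$ for all $i \le e$ differs from \eqref{eq:target} by $o(1)$ as $k \to \infty$, uniformly in the functions $c_{abT}$.
\end{prop}

When $y[Y]$ is invertible, we can form the Schur complement
\[s(y) = M[Z] - M[Z, Y]\, M[Y]^{-1} M[Y, Z].\]
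Projection to the coordinates in $Z$ identifies $W_i(M)$ with $W_i(s)$. It also identifies the forms $b_i$. To see this, note that ${w'}^\top$ may be replaced in the formula for $b_i$ by any row vector with the same reduction. As $y$ is symmetric, $({w'_Z}^\top, -{w'_Z}^\top M[Z,Y]M[Y]^{-1})$ is such a vector. So $s$ has Cassels type.

Fix distinct $p, q \in Z$. Suppose that $N = y[Y]^{-1}$ admits distinct indices $a_1, \dots, a_\ell, b_1, \dots, b_\ell$ in $Y$ with
\begin{equation}\label{eq:pattern}
N_{a_ia_j} = N_{b_ib_j} = 0, \qquad N_{a_ib_j} = \begin{cases} 1 & \text{if } i < j, \\ 0 & \text{if } i \ge j.\end{cases}
\end{equation}
For $z \in \{0,1\}^\ell$, let $y^z$ be obtained from $y$ by flipping the entries at $\{p, a_i\}$ and $\{q, b_i\}$ for each $i$ with $z_i = 1$. Expand
\[s(y^z) = \sum_{J \subseteq [\ell]} s_J \prod_{i \in J} z_i.\]
We write $\mathbf e_{pq}$ for the matrix with a $1$ in position $(p, q)$ and zeros elsewhere.

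\begin{lem}\label{lem:expand}
The matrices $s_J$ have the following properties.
\begin{enumerate}
\item If $|J| \ge 2$, then $s_J$ is divisible by $2^{\lceil |J|/2 \rceil - 1}$.
\item If $|J| = 2$, then $s_J \equiv \mathbf e_{pq} + \mathbf e_{qp} \bmod 2$.
\item If $|J| = 4$, then $s_J$ is divisible by $4$ outside the positions $(p,p)$ and $(q,q)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $M(y^z) = \sum_t 2^t F_t(z)$, where $F_t$ collects the terms with $|T| = t$. For $c_{abT}(y^z)$ to depend on $z_i$, the set $T \cup \{a, b\}$ must contain $\{p, a_i\}$ or $\{q, b_i\}$. So it depends on at most $|T| + 1$ of the variables, and $\deg F_t \le t + 1$. Also $F_0[Y]$ is constant, so $\deg F_t[Y] \le 2t$ for all $t$. Expanding the inverse as a geometric series gives
\[M[Y]^{-1} = \sum_t 2^t G_t, \qquad \deg G_t \le 2t,\]
with $G_0 \equiv N$ and $G_1 \equiv N F_1[Y] N$ modulo $2$. Apart from $M[Z]$, the matrix $s$ is a sum of terms
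\[-2^{t_1 + t_2 + t_3}\, F_{t_1}[Z, Y]\; G_{t_2}\; F_{t_3}[Y, Z],\]
of degree at most $t_1 + 2t_2 + t_3 + 2$. This proves (1).

Modulo $2$, the nonconstant part of $F_0[Z, Y]$ is $\Lambda = \sum_i z_i(\mathbf e_{pa_i} + \mathbf e_{qb_i})$. So the terms of degree two in $s$ are, modulo $2$, those of $\Lambda N \Lambda^\top$. Part (2) now follows from \eqref{eq:pattern}.

Modulo $4$, degree four occurs only for $(t_1, t_2, t_3) = (0,1,0)$. The terms of this degree are those of $2\Lambda N \Phi N \Lambda^\top$, where $\Phi$ is the quadratic part of $F_1[Y]$. For $a, b \in Y$ and $|T| = 1$, the function $c_{abT}$ can depend on two variables in only two cases. Either $T = \{p\}$ and $a, b$ are both among the $a_i$, or $T = \{q\}$ and they are both among the $b_i$. By \eqref{eq:pattern}, we get $(N\Phi N)_{a_ib_j} = (N \Phi N)_{b_ja_i} = 0$. So $\Lambda N \Phi N \Lambda^\top$ is supported on $(p,p)$ and $(q,q)$.
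\end{proof}

We also need a symmetrization argument, which is due to Alon and Beigel \cite{AB}. A \emph{subcube} of $\{0,1\}^\ell$ is a subset obtained by fixing some of the variables.

\begin{lem}\label{lem:ramsey}
Fix a finite abelian group and integers $d$ and $m$, and let $\ell$ be sufficiently large. For any polynomial on $\{0,1\}^\ell$ of degree at most $d$ with coefficients in this group, $\{0,1\}^\ell$ can be partitioned into $m$-dimensional subcubes on each of which the polynomial is symmetric in the free variables.
\end{lem}
\begin{proof}
We use induction on $d$, the case $d = 0$ being trivial. By Ramsey's theorem, there is a large set of variables on which all coefficients of degree $d$ are equal. After any assignment to the other variables, the polynomial is a symmetric polynomial plus one of degree less than $d$. Apply the inductive hypothesis to the latter. The former stays symmetric on subcubes.
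\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bits}]
Given that $y[Y]$ is invertible, $s \bmod 2$ is a uniformly random alternating matrix. This gives the case $e = 1$. To pass from $e$ to $e + 1$, fix subspaces $\F_2^Z = U_1 \supseteq \dots \supseteq U_e$. For an alternating form $b$ on $U_e$, let $\mathcal E(b)$ be the event that $y[Y]$ is invertible, that $W_i(s) = U_i$ for $i \le e$, and that $b_e = b$. Since $W_{e+1}$ is the kernel of $b_e$, it suffices to show that the probabilities of the $\mathcal E(b)$ agree up to $o(1)$. The restrictions $\omega_{pq}$ of the matrices $\mathbf e_{pq} + \mathbf e_{qp}$ span the alternating forms on $U_e$. So we only need to compare $\mathcal E(b)$ with $\mathcal E(b + \omega_{pq})$ for fixed $p \ne q$.

Take $m$ large, then $\ell$ large, and then $k$ large. Conditioned on invertibility, $N$ is uniform among invertible alternating matrices. A uniformly random alternating matrix has the pattern \eqref{eq:pattern} on one of $\lfloor k/2\ell \rfloor$ disjoint sets of indices with probability $1 - o(1)$. As $p_k > 0.4$, the same is true of $N$. For each such $y[Y]$, choose one occurrence of the pattern. The matrices $y$ with this $y[Y]$ are then partitioned into cubes $\{y^z\}$.

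By Lemma \ref{lem:expand}(1), the function $s(y^z) \bmod 2^{e+1}$ has degree at most $2e + 2$. Partition each cube using Lemma \ref{lem:ramsey}. Each subcube is itself a cube $\{y^z\}$, for a new base point and a subsequence of the pairs $(a_i, b_i)$. So Lemma \ref{lem:expand} applies to it. On this subcube we have
\[s \equiv \phi(j) := \sum_i s_i \binom{j}{i} \pmod{2^{e+1}},\]
where $j$ is the number of free variables equal to $1$, and $s_i = s_J$ for some $J$ of size $i$.

Put $h = 2^{e+1}$. The difference $\binom{j + h}{2} - \binom j2$ is an odd multiple of $2^e$. In general,
\[\binom{j + h}{i} - \binom ji = \sum_{t = 1}^{i} \binom ht \binom{j}{i - t}\]
has $2$-adic valuation at least $e + 1 - \lfloor \log_2 i \rfloor$. For $i = 1$, $i = 3$, and $i \ge 5$, we have $\lceil i/2 \rceil - 1 \ge \lfloor \log_2 i \rfloor$. So these $i$ contribute nothing to $\phi(j + h) - \phi(j)$ modulo $2^{e+1}$. Parts (2) and (3) of Lemma \ref{lem:expand} now give
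\[\phi(j + h) \equiv \phi(j) + 2^e(\mathbf e_{pq} + \mathbf e_{qp} + \zeta \mathbf e_{pp} + \zeta' \mathbf e_{qq}) \pmod{2^{e+1}}\]
for some $\zeta, \zeta' \in \{0,1\}$ depending on $j$.

Suppose that $j + h \le m$. The spaces $W_1, \dots, W_e$ depend only on $s \bmod 2^e$, so they are the same at $j$ and $j + h$. Both forms $b_e$ are alternating, so $\zeta w_p + \zeta' w_q = 0$ for all $w \in W_e$. It follows that the bilinear form $\zeta \mathbf e_{pp} + \zeta' \mathbf e_{qq}$ vanishes on $W_e$. Thus $\mathcal E(b)$ holds at $j$ if and only if $\mathcal E(b + \omega_{pq})$ holds at $j + h$. The binomial distribution of $j$ is within $O(h/\sqrt m)$ of its translate by $h$ in total variation. Letting $m$ grow finishes the proof.
\end{proof}

\subsection{Passing to quasirandom systems}

We now deduce Theorem \ref{thm:matrix}. Take $k$ so large that the error in Proposition \ref{prop:bits} is at most $\epsilon/2$.

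For each system in the sequence, choose independent uniform $i_1, i_2, \ldots \in I$. Form the random array
\[C(a, b, T) = c\big(i_a, i_b, \{i_t : t \in T\}\big),\]
indexed by positive integers $a, b$ and finite sets $T$ of positive integers. Its law is invariant under permutations of the positive integers. Since $\Z_2$ is compact, every subsequence has a further subsequence along which the array converges in law. It is enough to work along one of these, and we now write $C$ for the limit.

Identify $Z \cup Y$ with $\{1, \dots, r + k\}$. The first $r + k$ samples are distinct with probability tending to one. The event in the theorem depends on finitely many digits of the array, so its probability converges to that of the same event for $C$. Having Cassels type is a closed condition, so the matrix $M_{Z \cup Y}$ built from $C$ has Cassels type almost surely. Its reduction is almost surely alternating.

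We apply the Aldous--Hoover--Kallenberg representation theorem for exchangeable arrays \cite[Theorem 7.22]{Kal}. It gives independent uniform variables $\upsilon_J \in [0,1]$, indexed by finite sets $J$, such that $C(a, b, T)$ is a measurable function of the $\upsilon_J$ with $J \subseteq T \cup \{a, b\}$. These functions are compatible with permutations of the indices.

Put $y_{ab} = C(a, b, \emptyset) \bmod 2$. For fixed $\upsilon_\emptyset$, consider the symmetric kernel
\[\mathcal K(\upsilon_{\{1\}}, \upsilon_{\{2\}}) = \EE\big[(-1)^{y_{12}} \,\big|\, \upsilon_\emptyset, \upsilon_{\{1\}}, \upsilon_{\{2\}}\big].\]
The hypothesis $\dev \mathbf B \to 0$ says that $(-1)^{y_{12} + y_{23} + y_{34} + y_{41}}$ has mean zero. This mean is the expected trace of the fourth power of the self-adjoint operator with kernel $\mathcal K$. So $\mathcal K = 0$ almost surely. Hence, given $\upsilon_\emptyset$ and all the $\upsilon_{\{a\}}$, each $y_{ab}$ with $a \ne b$ is an unbiased function of $\upsilon_{\{a,b\}}$.

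We may therefore generate $\upsilon_{\{a,b\}}$ in two steps. First draw one value conditioned on $y_{ab} = 0$ and one conditioned on $y_{ab} = 1$. Then choose between them with an independent fair bit, which is $y_{ab}$. Now condition on everything except these bits. The entry $C(a, b, T)$ becomes a function of $y[T \cup \{a, b\}]$. There are finitely many $y$, so almost surely all the resulting matrices $M(y)$ have Cassels type and reduce to $y$. Proposition \ref{prop:bits} applies to the conditional probability, and averaging proves Theorem \ref{thm:matrix}. \qed

\subsection{Counting curves and cohomology classes}

Fix $K$, and let $\mathfrak a$ run over representatives of its ideal classes. Each curve has a model $(A, B)$ whose ideal is one of these $\mathfrak a$, and this model is unique up to the action of units. Choose a fundamental domain for the units in the usual way, in terms of the numbers $\max(|A|_v^{1/4}, |B|_v^{1/6})$. The curves of height at most $X$ then correspond to the pairs in $\mathfrak a^4 \times \mathfrak a^6$ that are primitive at every finite place and lie in
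\[t \cdot \cR = \{(t^4A, t^6B) : (A, B) \in \cR\}, \qquad t^{2n} = X\, N\mathfrak a.\]
Here $\cR \subset (K \otimes \R)^2$ is bounded, with boundary of measure zero. Let $\cR_\Omega$ be the part of $\cR$ where the cubic has three real roots exactly at the places of $\Omega$. By the standard sieve for primitivity, the number of curves in such a region that satisfy finitely many congruence conditions is asymptotic to the corresponding adelic volume. The total has order $X^{10}$.

\begin{proof}[Proof of Proposition \ref{prop:quasi}(1)]
Condition (G1) fails with density zero by Hilbert irreducibility, and (G3) is handled by the choice of $C_K$. The events $v \in \Omega(E)$ are asymptotically independent. Each has probability $\vartheta = 2/(5\sqrt{27})$, which is the proportion of $[-1,1]^2$ where $4A^3 + 27B^2 < 0$. Since $2\vartheta(1 - \vartheta) > 0.14$, condition (G4) fails with density $O(1/n)$.

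At a prime $\mathfrak q$ that is not small, (G2) fails with density at most $3/N\mathfrak q^2$. These densities sum to at most $6/n$. To control the large primes, suppose that $\mathfrak q$ is prime to $6\mathfrak a$, that $\mathfrak q^2 \mid 4A^3 + 27B^2$, and that $AB \ne 0$. Then $N \mathfrak q \ll_K X^6$. If $\mathfrak q \mid A$, then $\mathfrak q \mid B$, which leaves $O_K(X^{10}/N\mathfrak q^2)$ pairs. Otherwise $A$ confines $B$ to two classes modulo $\mathfrak q^2$, which leaves $O_K(X^{10}/N\mathfrak q^2 + X^4)$ pairs. So the primes of norm above $C$ account for $O_K(X^{10}/C + X^{10}/\log X)$ curves. We let $X$ and then $C$ tend to infinity.
\end{proof}

The next lemma counts classes that are not Selmer elements of any twist. The method is that of Bhargava and Shankar \cite{BS}, in the adelic form given by Poonen \cite{Poo}. Our group is anisotropic, so there are no cusps.

\begin{lem}\label{lem:count}
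Fix $\Omega$ and $\eta \in \{0, u^+, u^-, u^0\}^{\Omega}$, with $\eta_v = u^0$ for some $v$. Consider the pairs $(E, \kappa)$ in which $E$ is good, $H(E) \le X$, $\Omega(E) = \Omega$, and $\kappa \in \cS(E)$ has real localization $\eta$. As $X \to \infty$, their number is at most
\[\big(2^{1 - |\Omega|} + o(1)\big) \cdot \#\{E : H(E) \le X,\ \Omega(E) = \Omega\}.\]
\end{lem}
\begin{proof}
We may assume that there is such a pair. All the forms $Q_\kappa$ have determinant $-1$, are isotropic at the finite places, and have signatures determined by $\eta$. By Hasse--Minkowski, they are isometric to one form $Q$, which is anisotropic. Let $G = \mathrm{SO}(Q)$. The quotient $G(K) \backslash G(\Ad)$ is compact, with Tamagawa volume $2$.

Let $V$ be the five-dimensional space of traceless self-adjoint operators for $Q$. Let $\varpi(T) = (A, B)$ record the characteristic polynomial $x^3 + Ax + B$ of $T \in V$. Over a field $k \supseteq K$, multiplication by $\theta$ is self-adjoint for $Q_\delta$. This gives a bijection between the $\delta \in H^1(k, E[2])$ with $Q_\delta \cong Q$ and the $G(k)$-orbits above $(A, B)$. The stabilizers are $E(k)[2]$; see \cite[Section 4]{BG}. By (G1), our pairs give distinct $G(K)$-orbits with trivial stabilizer.

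Fix $\mathfrak a$. For finite $v$, let $C_v$ be the set of local pairs $(A, B)$ that are primitive for $\mathfrak a$ and satisfy the relevant one of (G2) and (G3). It is compact and open, and the discriminant does not vanish on it. Call an orbit in $V(K_v)$ \emph{relevant} if it lies above $C_v$ and its class is in the Kummer image. Choose a compact open $\Lambda_v \subset V(K_v)$ that meets every relevant orbit.

For almost all $v$, we can take $\Lambda_v = V(\mathcal O_v)$. Indeed, by (G2), $\mathcal O_v[\theta]$ is the maximal order, and each Kummer class is represented by a unit $\delta$ of it. The lattice $\mathcal O_v[\theta]$ is then unimodular for $Q_\delta$, so it is isometric to the standard lattice for $Q$.

For $T \in \Lambda_v$ in a relevant orbit, put
\[\varphi_v(T) = \vol\{g \in G(K_v) : gT \in \Lambda_v\}^{-1},\]
and put $\varphi_v = 0$ elsewhere. This function is locally constant with compact support. For almost all $v$, it is at most $\mathbf 1_{V(\mathcal O_v)}/\vol G(\mathcal O_v)$.

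At infinity, choose a bounded, piecewise continuous section $\varsigma$ of $\varpi$ over $\cR_\Omega$ with values in the orbits prescribed by $\eta$. For instance, use normal forms whose entries are the real and imaginary parts of the roots. Choose a continuous $\psi \ge 0$ on $G(K \otimes \R)$ with compact support and integral one. Let $\varphi_\infty(T)$ be the average of $\psi(g)$ over the finitely many $g$ with $g\varsigma(\varpi(T)) = T$, or zero if there are none. This function is bounded, compactly supported, and Riemann integrable.

Put $\varphi(T) = \varphi_\infty(T/t^2) \prod_{v \nmid \infty} \varphi_v(T)$. For every orbit that we are counting, $\int_{G(\Ad)} \varphi(g^{-1}T)\, dg = 1$. So the number of these orbits is at most
\begin{equation}\label{eq:unfold}
\int_{G(K) \backslash G(\Ad)} \sum_{T \in V(K)} \varphi(g^{-1}T)\, dg.
\end{equation}
Outside a large finite set of places, replace $\varphi_v$ by its majorant. The inner sum is then a Riemann sum over finitely many lattice cosets. As $t \to \infty$, it is asymptotic to the integral of the majorant over $V(\Ad)$. The quotient is compact, so we can integrate this asymptotic over $g$. The product of the $\vol G(\mathcal O_v)$ converges. Enlarging the finite set therefore bounds \eqref{eq:unfold} by $2 + o(1)$ times the product of the local integrals of $\varphi$.

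Away from the discriminant locus, the volume form on $V$ is a function $c$ times $dg\, dA\, dB$. This function is invariant, nowhere zero, and homogeneous of degree $5 - 2 - 3 = 0$, so it is a constant in $K^\times$. The local integral at $v$ is thus $|c|_v$ times the volume of the set of invariants, times the number of relevant orbits above one point divided by $|E(K_v)[2]|$. This last ratio is
\[\frac{|E(K_v)/2E(K_v)|}{|E(K_v)[2]|} = |2|_v^{-1}\]
at a finite place. It is $1/4$ at a place of $\Omega$, and $1/2$ at any other real place. The product of the ratios is $2^{2n} \cdot 4^{-|\Omega|} \cdot 2^{|\Omega| - 2n} = 2^{-|\Omega|}$, and $\prod_v |c|_v = 1$. So \eqref{eq:unfold} is at most $2^{1 - |\Omega|} + o(1)$ times the volume of $t \cdot \cR_\Omega \times \prod_v C_v$. Enlarging each $C_v$ to the set of all primitive pairs and summing over $\mathfrak a$ gives the lemma.
\end{proof}

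\begin{proof}[Proof of Proposition \ref{prop:quasi}(2)]
Let $E$ be good, and take distinct $a, b \in I(E)$. Let $\cS_{ab}$ be the group in (D) for $\Sigma = \{v_a, v_b\}$. Define
\[m_{ab} = \frac14 \sum_{S \subseteq \{a, b\}} |\Sel_2(E^S)|, \qquad \rho_{ab} = \frac14 \sum_{S \subseteq \{a,b\}}\ \sum_{\kappa \in \Sel_2(E^S)} \varepsilon_a(\kappa)\varepsilon_b(\kappa).\]
Let $\tau_{ab}$ be the number of $\kappa \in \cS_{ab}$ that equal $u^0$ at both $v_a$ and $v_b$. We claim that
\begin{equation}\label{eq:identity}
\rho_{ab} = \tfrac19 m_{ab} + \tfrac43 \tau_{ab}.
\end{equation}
Let $\nu$ be the order of the kernel of $\cS_{ab} \to H_{v_a} \oplus H_{v_b}$. By (D) and (R), there are two possibilities for the image.
\begin{itemize}
\item It is a product of two lines, each generated by $u^+$ or $u^-$. Then $(m_{ab}, \rho_{ab}, \tau_{ab}) = (9\nu/4, \nu/4, 0)$.
\item It is the graph of an isomorphism that sends $u^0$ to $u^0$. Then $(m_{ab}, \rho_{ab}, \tau_{ab}) = (3\nu/2, 3\nu/2, \nu)$.
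\end{itemize}
In both cases, \eqref{eq:identity} holds.

Now average over $E$ and over distinct $a, b \in I(E)$. By \eqref{eq:three} and invariance under twisting, $m_{ab}$ has mean at most $3 + o(1)$. The classes counted by $\tau_{ab}$ have $2^{|\Omega| - 2}$ possible real localizations. So $\tau_{ab}$ has mean at most $1/2 + o(1)$, by Lemma \ref{lem:count} and part (1). Hence $\rho_{ab}$ has mean at most $1 + o(1)$. The class $\kappa = 0$ contributes exactly $1$. Using invariance under twisting again, we get
\[\EE \sum_{0 \ne \kappa \in \Sel_2(E)} \frac{1}{|I|(|I| - 1)} \sum_{a \ne b} \varepsilon_a(\kappa)\varepsilon_b(\kappa) \le o(1).\]
The inner average is at least $\beta(\kappa)^2 - 1/(|I| - 1)$. By (G4) and \eqref{eq:three}, this proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quasi}(3)]
Suppose that $\Sel_2(E) = 0$, and write $\mathbf B = \mathbf B(E)$. For distinct $a, b \in I$, let $\kappa_{ab} \in \cS$ be the class with $\lambda_v = 1$ exactly at $v_a$ and $v_b$. For $c \ne a, b$, we have $\varepsilon_c(\kappa_{ab}) = (-1)^{\mathbf B_{ac} + \mathbf B_{bc}}$. So $\dev \mathbf B$ is the average of $\beta(\kappa_{ab})^2$ over $a \ne b$, up to $O(1/n)$.

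If $\mathbf B_{ab} = 0$, then $\kappa_{ab}$ is a nonzero element of $\Sel_2(E^{\{a,b\}})$. These pairs contribute $o(1)$ by part (2) and invariance under twisting.

If $\mathbf B_{ab} = 1$, then $\kappa_{ab}$ is one of the classes counted by $\tau_{ab}$. The mean of $\beta^2$ over the $2^{|\Omega| - 2}$ possible real localizations of such a class is $O(1/n)$. By Lemma \ref{lem:count}, these pairs contribute $O(1/n)$.
\end{proof}

This completes the proof of Proposition \ref{prop:quasi}, and with it the proof of Theorem \ref{thm:main}.

\end{document}
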